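# On the spaces of $\bar\partial$-harmonic forms and harmonic spinors on almost Hermitian 4-manifolds and spin manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two classical spaces of harmonic sections have unbounded dimension as the metric varies. Every compact almost symplectic 4-manifold, in particular every symplectic one, has compatible metrics with arbitrarily large Hodge number $h^{0,1}_{\bar\partial}$. Every compact spin manifold of dimension at least 3 has metrics with arbitrarily many independent harmonic spinors, which settles a conjecture going back to Hitchin. Both proofs use rapidly oscillating metrics to imitate zero-order terms.

## 1. Introduction

Let $(M,J,\omega,g)$ be a compact almost Hermitian manifold. The Dolbeault Laplacian
$$\Delta_{\bar\partial}=\bar\partial\bar\partial^*+\bar\partial^*\bar\partial$$
is elliptic, so its kernel $\mathcal H^{p,q}_{\bar\partial}$ on $(p,q)$-forms has finite dimension $h^{p,q}_{\bar\partial}$. The Bott–Chern Laplacian gives numbers $h^{p,q}_{\partial+\bar\partial}$ in the same way [PT22]. When $J$ is integrable, these are dimensions of cohomology groups. On a complex surface they are determined by $b_1$, $b^+$ and $b^-$, see [ST23, Section 7].

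Kodaira and Spencer asked whether $h^{p,q}_{\bar\partial}$ is independent of the metric for every $J$ [Hir54, Problem 20]. Holt and Zhang gave a negative answer by explicit computations on the Kodaira–Thurston manifold, where they also found almost Kähler structures with arbitrarily large $h^{0,1}_{\bar\partial}$ [HZ22a, HZ22b]. Sillari and Tomassini [ST23] extended the question to other Laplacians, and to the almost symplectic setting in which $\omega$ is fixed and the compatible metric varies. Several of the numbers they study are determined or bounded by Betti numbers. This suggests the following question.

> When the dimension of a harmonic space depends on the metric, is it at least bounded?

On an almost Kähler 4-manifold, $\mathcal H^{0,1}_{\bar\partial}$ is the space of negative harmonic spinors of the canonical $\mathrm{spin}^c$ structure. For spin manifolds, the question has had a conjectural answer since Hitchin showed that the space of harmonic spinors on $S^3$ can be arbitrarily large.

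**Conjecture** (see [Hit74, Bär96]). *On every compact spin manifold of dimension $n\ge3$, the dimension of the space of harmonic spinors is an unbounded function of the metric.*

A metric with at least one harmonic spinor is known to exist for $n\equiv0,\pm1\pmod 8$ [Hit74], for $n\equiv3\pmod4$ [Bär96], and for $n\ge6$ [CSS18]. Generic metrics have only the harmonic spinors forced by the index theorem [ADH09]. To our knowledge, unboundedness was known only on special manifolds, and in dimensions 4 and 5 even the existence of one harmonic spinor was open in general.

We treat both settings by one method. The first result (Theorem 4.2 and Corollary 4.3) shows that the phenomenon found by Holt and Zhang occurs on every almost symplectic 4-manifold.

**Theorem A.** *Let $(M,J,\omega,g)$ be a compact almost Hermitian 4-manifold and let $N\in\mathbb N$. There is a compatible triple $(J',\omega,g')$, with the same $\omega$, such that*
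$$h^{1,2}_{\partial+\bar\partial}\ \ge\ h^{0,1}_{\bar\partial}\ \ge\ N .$$
*It can be chosen arbitrarily $C^0$-close to the given triple, and equal to it outside any given non-empty open set. In particular, $h^{0,1}_{\bar\partial}$ is unbounded on the almost Kähler metrics of every compact symplectic 4-manifold.*

Here $J'$ changes with the metric. We make no claim about unboundedness for a fixed $J$.

The second result (Theorem 5.4) proves the conjecture in all dimensions.

**Theorem B.** *Let $M$ be a compact spin manifold of dimension $n\ge3$ and let $N\in\mathbb N$. There is a Riemannian metric on $M$ with at least $N$ linearly independent harmonic spinors. It can be chosen equal to any given metric outside any given non-empty open set.*

The hypothesis $n\ge3$ is necessary, since on a surface the dimension is bounded in terms of the genus [Hit74].

In section 3 we show that a circularly polarized wave in the metric, of frequency $k$ and amplitude $k^{-1/2}$, acts in the limit as a zero-order term. Superposing such waves produces a large class of zero-order terms. In sections 4 and 5 we choose a zero-order term that gives a flat model a large kernel. We then show that this kernel survives, up to a bounded loss, when the model is placed in $M$ and the term is replaced by waves.

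Several ingredients come from earlier work. The waves are in the spirit of Nash's twists [Nas54]. Their second-order effect on a Dirac eigenvalue was computed on the flat 3-torus by Downes, Levitin and Vassiliev [DLV13]. Producing commutators by fast oscillation is a standard device in control theory. The persistence argument adapts Colin de Verdière's use of Arnold's transversality hypothesis [CdV88]. Lattice points on circles are also the source of large multiplicities in [HZ22a].

## 2. Preliminaries

Throughout, $M$ is compact, connected and without boundary.

A *family* depends continuously on a parameter $s$ in a closed ball of a finite-dimensional space. For smooth objects, continuity refers to the $C^\infty$ topology. The members of a compactly supported family are supported in one compact set. Every compactly supported family of real functions can be written as
$$f_s=\rho_{+}^2-\rho_-^2,\qquad \rho_+=\chi\sqrt{C^2+f_s},\quad \rho_-=C\chi,\tag{2.1}$$
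where $C$ is large and the cut-off $\chi$ equals $1$ on the supports.

Given an open set $\Omega$, we write $T\approx_\varepsilon T'$ if $T-T'$ is a differential operator of order at most one, compactly supported in $\Omega$, with coefficients bounded by $\varepsilon$. It then has norm $O(\varepsilon)$ from $H^1$ to $L^2$.

**Almost Hermitian 4-manifolds.** For a $(0,1)$-form $\alpha$, the form $*\alpha$ is a constant multiple of $\omega\wedge\alpha$. Hence $\mathcal H^{0,1}_{\bar\partial}$ is the kernel of the elliptic operator
$$P\colon A^{0,1}\to A^{0,2}\oplus A^{0,0},\qquad P\alpha=\Big(\bar\partial\alpha,\ \frac{i\,d(\omega\wedge\alpha)}{\omega^2}\Big).$$
We let $b\in A^{0,1}$ act as the zero-order operator $\alpha\mapsto(b\wedge\alpha,0)$.

Let $\Phi$ be a real automorphism of $T^*M$ whose extension to forms fixes $\omega$. Then $\Phi(\Lambda^{1,0})$ is the bundle of $(1,0)$-forms of an $\omega$-compatible structure $J_\Phi$. If $P'$ is the operator of $(J_\Phi,\omega)$, we set $P_\Phi=\Phi^{-1}P'\Phi$. It acts on the same bundles as $P$.

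**Spin manifolds.** Let $Cl=Cl^0\oplus Cl^1$ be the real Clifford algebra with generators $e_1,\dots,e_n$ and $e_i^2=-1$. The monomials $e_I$ are declared orthonormal. We use the $Cl$-linear Dirac operator $D$ [LM89, II.7], which acts on the spinor bundle with fibre $Cl$. The complexification of $D$ is a sum of $2^{\lceil n/2\rceil}$ copies of the usual complex Dirac operator, up to sign. It therefore suffices to make $\ker D$ large.

An operator is *admissible* if it is symmetric, odd, and commutes with right multiplication by $Cl$. The operator $D$ is admissible. Likewise, a bilinear form $\sigma$ on a graded right $Cl$-module is *admissible* if it is symmetric, vanishes on pairs of equal parity, and satisfies $\sigma(\phi e_i,\psi)=-\sigma(\phi,\psi e_i)$.

An endomorphism of $Cl$ commuting with right multiplications is a left multiplication, and $e_I^T=(-1)^{|I|(|I|+1)/2}e_I$. So the admissible forms on $Cl$ are exactly the forms $\langle A\,\cdot,\cdot\rangle$ with
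$$A\in\mathcal A:=\operatorname{span}\{e_I:\ |I|\equiv3 \bmod 4\}.$$
The same holds for complex bilinear forms after complexification. A *potential* is a smooth compactly supported function with values in $\mathcal A$.

**Finite-dimensional reduction.** Let $T\colon X_0\oplus X_1\to Y_0\oplus Y_1$ have blocks $T_{ij}\colon X_j\to Y_i$, with $T_{11}$ invertible. Then
$$\ker T\cong\ker S(T),\qquad S(T):=T_{00}-T_{01}T_{11}^{-1}T_{10}.\tag{2.2}$$
We also use Brouwer's theorem in the following form: a continuous map $F$ on the ball $|s|\le r$ with $|F(s)-s|\le r$ has a zero.

**Lemma 2.1.** *Let $T$ be a Fredholm operator on a Hilbert space. For $s\in\operatorname{Hom}(\ker T,\operatorname{coker}T)$, let $R_s$ be a bounded operator, linear in $s$, that induces the map $s$. Then there are $r,\varepsilon>0$ such that every family $(T_s)_{|s|\le r}$ with $\|T_s-T-R_s\|\le\varepsilon$ has a member with $\dim\ker T_s=\dim\ker T$.*

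*Proof.* Take $X_0=\ker T$ and $Y_1=\operatorname{im}T$, with their orthogonal complements. Then $|S(T_s)-s|\le C(|s|^2+\varepsilon)$ for small $r$ and $\varepsilon$. Choosing first $r$ and then $\varepsilon$, we obtain a zero of $s\mapsto S(T_s)$, and (2.2) applies. ∎

## 3. Oscillating metrics and zero-order terms

In this section we approximate operators with an added zero-order term by the operators of actual metrics. We begin with the almost Hermitian case.

**Proposition 3.1.** *Let $(M,J,\omega,g)$ be an almost Hermitian 4-manifold and $\Omega\subset M$ a coordinate ball. Let $b_s$ be a family of $(0,1)$-forms compactly supported in $\Omega$, and let $\varepsilon>0$. There is a family $\Phi_s$ of automorphisms fixing $\omega$ such that*
$$\Phi_s\approx_\varepsilon\mathrm{Id},\qquad P_{\Phi_s}\approx_\varepsilon P+b_s .$$

*Proof.* Every $(0,1)$-form equals $i\eta^{0,1}$ for a real 1-form $\eta$. By (2.1), $b_s$ is a finite sum of terms $i\rho^2\bar\partial x$, where $x$ is plus or minus a real coordinate. Consider one such term.

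Choose a $(1,0)$-coframe on $\Omega$ with $\omega=\frac i2\sum\phi^j\wedge\bar\phi^j$ and $\phi^1$ proportional to $\partial x$. Put $a=\rho/\sqrt k$ and define a real automorphism $\Psi_k$ by
$$\phi^1\mapsto\phi^1,\qquad\phi^2\mapsto\psi:=\sqrt{1+a^2}\,\phi^2+a\,e^{ikx}\bar\phi^2 .$$
It fixes $\omega$, is the identity off the support of $\rho$, and tends uniformly to the identity as $k\to\infty$. Moreover,
$$d\bar\psi=d\bar\phi^2-ika\,e^{-ikx}dx\wedge\phi^2+O(k^{-1/2}).$$

Let $\alpha=f_1\bar\phi^1+f_2\bar\phi^2$. Up to operators with coefficients $O(k^{-1/2})$ applied to $\alpha$, we have
$$d(\Psi_k\alpha)\wedge\phi^1\wedge\psi=d\alpha\wedge\phi^1\wedge\phi^2-ika^2f_2\,dx\wedge\phi^2\wedge\phi^1\wedge\bar\phi^2=(\bar\partial\alpha+i\rho^2\bar\partial x\wedge\alpha)\wedge\phi^1\wedge\phi^2 .$$
Since $dx$ is a combination of $\phi^1$ and $\bar\phi^1$, we have $\omega\wedge dx\wedge\phi^2=0$. Hence $d(\omega\wedge\Psi_k\alpha)=d(\omega\wedge\alpha)$ up to the same kind of error. Thus the coefficients of $P_{\Psi_k}$ converge uniformly to those of $P+i\rho^2\bar\partial x$. The convergence is uniform in compact families of data.

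Now add the terms one at a time. If $\Phi$ has been constructed, apply the above to $J_\Phi$, with a coframe depending continuously on $s$. This gives
$$P_{\Psi_k\Phi}\longrightarrow P_\Phi+i\rho^2(\Phi^{-1}dx)^{0,1}.$$
The new term differs from $i\rho^2\bar\partial x$ by $O(|\Phi-\mathrm{Id}|)$. Taking each successive frequency large enough proves the claim. ∎

We turn to the Dirac operator. Let $\Omega=T^{n-1}\times(-2,2)$ be a flat open subset of a spin manifold, with Euclidean coordinates $x_1,\dots,x_n$ and angles of period $2\pi$. Spinors on $\Omega$ are $Cl$-valued functions, periodic or antiperiodic in each angle, and $D=\sum e_\mu\partial_\mu$.

Consider coframes $\theta=(\theta^1,\dots,\theta^n)$ that are $C^0$-close to $(dx_1,\dots,dx_n)$, equal to it outside a compact subset of $\Omega$, and have the same volume form. Declaring $\theta$ orthonormal defines a new metric on the manifold, and we use $\theta$ to identify its spinors with the old ones. If $\theta_1,\dots,\theta_n$ is the dual frame, its Dirac operator is
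$$D_\theta=\sum_\mu e_\mu\Big(\theta_\mu+\tfrac12\operatorname{div}\theta_\mu\Big)-\tfrac14\,c_\theta\Big(\sum_\mu\theta^\mu\wedge d\theta^\mu\Big).\tag{3.1}$$
Here $c_\theta(\theta^\lambda\wedge\theta^\mu\wedge\theta^\nu)=e_\lambda e_\mu e_\nu$ for distinct indices. To obtain (3.1), separate repeated from distinct indices in the connection term $\frac14\sum\langle\nabla_{\theta_\lambda}\theta_\mu,\theta_\nu\rangle e_\lambda e_\mu e_\nu$.

If $U$ is a function with values in the invertible elements of $Cl^0$, then $U^TD_\theta U$ is admissible. Its kernel is isomorphic to $\ker D_\theta$.

**Proposition 3.2.** *Let $V_s$ be a family of potentials compactly supported in $\Omega$, and let $\varepsilon>0$. There are families $\theta_s$ and $U_s$ as above, with $U_s=1$ outside a compact subset of $\Omega$, such that*
$$U_s^TD_{\theta_s}U_s\approx_\varepsilon D+V_s .$$

*Proof.* We argue by induction on the Clifford degree of $V_s$. In both steps $k$ is a large integer and $a=\rho/\sqrt k$.

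*Degree 3.* We take $U_s=1$. By (2.1), and since exchanging two indices changes the sign, $V_s$ is a finite sum of terms $\frac12\rho^2e_ie_je_l$. Suppose that a coframe $\theta$ has been constructed and that we want to add one such term.

Apply the Gram–Schmidt process for the metric of $\theta$ to $dx_i,dx_j,dx_l$, obtaining $\zeta_1,\zeta_2,\zeta_3$. Regard these as column vectors in the coframe $\theta$, and set
$$Q(\tau)=\cos\tau\,(\zeta_2\zeta_2^T-\zeta_3\zeta_3^T)+\sin\tau\,(\zeta_2\zeta_3^T+\zeta_3\zeta_2^T),\qquad R=\exp\big(aQ(kx_i)\big),\qquad\theta'=R\theta .$$
The matrix $R$ is symmetric, has determinant $1$, and tends uniformly to $1$.

The only terms in $\operatorname{div}\theta'_\mu$ that could be large come from differentiating the phase. They are the components of $k\,\partial_\tau(e^{-aQ(\tau)})\,dx_i$, which vanish because $Q(\tau)\,dx_i=0$ for all $\tau$. So $\operatorname{div}\theta'_\mu\to\operatorname{div}\theta_\mu$ uniformly.

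Next,
$$\sum\theta'^\mu\wedge d\theta'^\mu=\sum(R^2)_{\mu\nu}\,\theta^\mu\wedge d\theta^\nu-\tfrac12\sum[R,dR]_{\mu\nu}\wedge\theta^\mu\wedge\theta^\nu ,$$
and
$$[R,dR]=ka^2[Q,\partial_\tau Q]\,dx_i+O(k^{-1/2})=2\rho^2(\zeta_2\zeta_3^T-\zeta_3\zeta_2^T)\,dx_i+O(k^{-1/2}).$$
By (3.1), the coefficients of $D_{\theta'}$ converge uniformly to those of
$$D_\theta+\tfrac12\rho^2\,c_\theta(dx_i\wedge\zeta_2\wedge\zeta_3).$$
The new term is as close as we like to $\frac12\rho^2e_ie_je_l$ when $\theta$ is close enough to the flat coframe. The construction is continuous and uniform in $s$. Adding the terms one at a time proves the case of degree 3.

*From degree $d$ to degree $d+4$.* By (2.1), the top-degree part of $V_s$ is a finite sum of terms $\rho^2e_iAB$. Here $A$ and $B$ are monomials of degrees $d$ and $3$, with disjoint index sets not containing $i$. Both signs are available because $BA=-AB$. Write $V_s=V_s'+\rho^2e_iAB$, and set
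$$\chi(\tau)=e_i(A\cos\tau+B\sin\tau),\qquad U=\exp\big(a\chi(kx_i)\big),\qquad W=-ka\,e_i\chi'(kx_i).$$
The potential $W$ is a combination of $A$ and $B$, so it has degree at most $d$.

We have $\chi^Te_i+e_i\chi=0$, hence $U^Te_i=e_iU^{-1}$. Therefore
$$U^Te_i\,\partial_iU=ka\,e_i\chi'-\tfrac12ka^2e_i[\chi,\chi']+O(k^{-1/2}),$$
$$U^TWU=-ka\,e_i\chi'+ka^2e_i[\chi,\chi']+O(k^{-1/2}).$$
Since $[\chi,\chi']=[e_iA,e_iB]=2AB$, the sum of these two expressions tends to $\rho^2e_iAB$. The other derivatives of $U$ tend to $0$, and $U$ tends to $1$. So for large $k$,
$$U^T(D+V'_s+W)U\approx_{\varepsilon/2}D+V_s .$$

Fix such a $k$. The family $V_s'+W$ has one top-degree term fewer. By induction on the number of these terms, $D+V_s'+W$ is approximated to any accuracy by operators $U_s'^TD_{\theta_s}U_s'$. Taking $U_s=U'_sU$ finishes the proof. ∎

## 4. The spaces of $\bar\partial$-harmonic $(0,1)$-forms

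In this section we prove Theorem A. We first construct a model on $\mathbb C^2$.

Write $\partial_j=\partial/\partial z_j$ and identify $f_1d\bar z_1+f_2d\bar z_2$ with $f=(f_1,f_2)$. The flat operator is
$$P_0f=(\bar\partial_1f_2-\bar\partial_2f_1,\ \partial_1f_1+\partial_2f_2).$$
Let $\mathcal D\subset L^4$ be the completion of $C_c^\infty$ in the norm $\|\nabla f\|_{L^2}$. By Fourier transform, $P_0\colon\mathcal D\to L^2$ is an isomorphism. Its inverse $G_0$ is convolution with a kernel homogeneous of degree $-3$. For a smooth compactly supported $(0,1)$-form $b$, the operator $P_0+b$ is Fredholm of index zero.

**Lemma 4.1.** *For every $p_0\ge1$ there is a smooth compactly supported $b$ with $\dim\ker(P_0+b)=p_0+1$ and the following property. Every linear map $\ker(P_0+b)\to\operatorname{coker}(P_0+b)$ is induced by some smooth compactly supported $(0,1)$-form $b'$.*

*Proof.* Put $t=\log|z|$. For a complex function $\beta\in C_c^\infty((0,1))$, let
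$$\kappa=\exp\int_{-\infty}^t\beta,\qquad b=\kappa^{-1}\bar\partial\kappa .$$

*Step 1: reduction to an ODE.* If $f\in\ker(P_0+b)$, then $P_0f=(u,0)$ with $u$ smooth and compactly supported. Hence $f=(-\partial_2h,\partial_1h)$, where $h$ is the decaying solution of $\sum\partial_j\bar\partial_jh=u$. This identifies $\ker(P_0+b)$ with the space of smooth solutions, tending to zero at infinity, of
$$\sum_j\bar\partial_j(\kappa\,\partial_jh)=0.\tag{4.1}$$

Decompose $h$ into terms $y(t)Y$, where $Y$ is the restriction to $S^3$ of a harmonic polynomial of bidegree $(p,q)$. With $l=p+q$ and $m=p-q$, equation (4.1) becomes
$$\ddot y+2\dot y-l(l+2)y+\beta(\dot y+my)=0.\tag{4.2}$$
Regularity at the origin lets us normalize $y=e^{lt}$ for $t\le0$. For $t\ge1$ we then have
$$y=d_{p,q}(\beta)\,e^{lt}+C\,e^{-(l+2)t},$$
with $d_{p,q}$ holomorphic in $\beta$. Call $(p,q)$ *resonant* if $d_{p,q}(\beta)=0$.

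If $p=0$, then $y=e^{lt}$ for all $t$, so $(0,q)$ is never resonant. At a resonance, multiplying (4.2) by $\bar ye^{2t}$ and integrating gives
$$\int\big(|\dot y|^2+l^2|y|^2\big)e^{2t}\le\sup|\beta|\int\big(|\dot y|+l|y|\big)|y|\,e^{2t},$$
which forces $l\le2\sup|\beta|$. So only finitely many pairs can be resonant for $\beta$ in a bounded set.

*Step 2: making $(p_0,0)$ resonant.* Where $y\ne0$, the function $w=\dot y/y+m$ satisfies
$$\dot w=-(w-2p)(w+2q+2)-\beta w,\qquad w=2p\ \text{ for }t\le0.\tag{4.3}$$
Take $(p,q)=(p_0,0)$ and fix $t_0\in(0,1)$. First choose $\beta$ on $(-\infty,t_0+\delta]$, zero up to $t_0$ and positive afterwards. If $\delta$ is small, the solution $w$ of (4.3) has no zeros there. Extend $w$ to a smooth function $\mathbb R\to\mathbb C\setminus\{0\}$ that equals $-2$ on a neighbourhood of $[1,\infty)$. Now define $\beta$ on all of $\mathbb R$ by (4.3). Then $\beta\in C_c^\infty((0,1))$ and $(p_0,0)$ is resonant.

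*Step 3: removing the other resonances.* At a resonance, the Wronskian identity for (4.2) shows that the differential of $d_{p,q}$ is a non-zero multiple of
$$\gamma\longmapsto\int\gamma\,\kappa\,e^{2t}\varphi_{p,q}\,dt,\qquad\varphi_{p,q}=y(\dot y+my).$$
We claim that the functions $\varphi_{p,q}$ with $p\ge1$ are pairwise non-proportional on $(0,1)$.

Let $I(t)=\int_{t_0}^t\beta$. As $t\downarrow t_0$, equation (4.3) gives $w=2p-(2p+o(1))I$. Since $\varphi_{p,q}=wy^2$, it also gives
$$\frac{\dot\varphi_{p,q}}{\varphi_{p,q}}+\beta=w+\frac{4p(q+1)}w-2=2l-\big(2(m-1)+o(1)\big)I .$$
Thus the logarithmic derivative of $\varphi_{p,q}$ determines $l$ and $m$, which proves the claim.

It follows that some direction $\gamma$ is annihilated by the differential of $d_{p_0,0}$, but not by the differential at any other resonance. By the implicit function theorem, we can move $\beta$ slightly along a curve in $\{d_{p_0,0}=0\}$ tangent to $\gamma$. By the finiteness in Step 1, $(p_0,0)$ is then the only resonance. The kernel has dimension $p_0+1$. On the unit ball, its elements $h$ are exactly the homogeneous holomorphic polynomials of degree $p_0$.

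*Step 4: the cokernel.* Let $(v,v')\in L^2$ annihilate the image of $P_0+b$ under the bilinear pairing. Then
$$\partial_2v'=-\kappa\,\bar\partial_1(v/\kappa),\qquad\partial_1v'=\kappa\,\bar\partial_2(v/\kappa).$$
So $v$ determines $v'$, and $\sum\partial_j\big(\kappa\,\bar\partial_j(v/\kappa)\big)=0$. Outside a compact set $v$ is harmonic and square integrable, so it tends to zero. As $\kappa$ is radial, $v(z)=\kappa\,\tilde h(\bar z)$ for a decaying solution $\tilde h$ of (4.1). Since the index is zero, every such $\tilde h$ occurs.

Take $b'=\psi\sum z_j\,d\bar z_j$, with $\psi$ a function supported in the unit ball. By Euler's identity, the pairing induced by $b'$ is
$$(h,\tilde h)\longmapsto p_0\int\psi\,h(z)\,\tilde h(\bar z).$$
The monomials $z^\mu\bar z^\nu$ with $|\mu|=|\nu|=p_0$ are linearly independent on the ball. Hence every bilinear form arises from some $\psi$. ∎

**Theorem 4.2.** *Let $(M,J,\omega,g)$ be an almost Hermitian 4-manifold and $N\in\mathbb N$. There is an automorphism $\Phi$ fixing $\omega$ such that $h^{0,1}_{\bar\partial}(J_\Phi,\omega)\ge N$. It can be chosen arbitrarily $C^0$-close to the identity, and equal to it outside any given non-empty open set.*

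*Proof.* Let $\Pi$ and $\Pi'$ be the orthogonal projections onto $\ker P$ and $\ker P^*$. Let $G\colon L^2\to H^1$ satisfy $GP=1-\Pi$ and $PG=1-\Pi'$. Put $k_0=\operatorname{rank}\Pi'$, and take $b$ from Lemma 4.1 with $p_0+1\ge N+k_0$. Choose $b'_s$ linear in $s$ and inducing the map $s$. Let $B\subset\mathbb C^2$ be a ball about the origin containing the supports of all the forms $b_s=b+b'_s$.

The operator $(P_0+b)G_0=1+bG_0$ preserves $L^2(B)$ and induces the identity on $L^2(\mathbb C^2)/L^2(B)$. So its restriction $T$ to $L^2(B)$ has the same kernel and cokernel. Let $r,\varepsilon$ be given by Lemma 2.1 for $T$ and $R_s=b_s'G_0$.

Near a point of the given open set, choose coordinates $z$ and a unitary coframe that are standard at $z=0$. In these frames,
$$P=P_0+O(|z|)\nabla+O(1).$$
For small $\lambda>0$ and $u\in L^2(B)$, define
$$u_\lambda(z)=\lambda^{-2}u(z/\lambda),\qquad(G_\lambda u)(z)=\lambda\,(Gu_\lambda)(\lambda z).$$
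We claim that $G_\lambda\to G_0$ in norm, as operators $L^2(B)\to H^1(B)$.

Let $f(z)=\chi(z)\lambda^{-1}(G_0u)(z/\lambda)$, where $\chi$ is a fixed cut-off equal to $1$ near $0$. The decay of the kernel of $G_0$ bounds both $G_0u$ and $|z|\nabla G_0u$ in $L^2(\mathbb C^2)$ by $C\|u\|$. Hence
$$\|f\|+\|Pf-u_\lambda\|\le C\lambda\|u\|.$$
Therefore $Gu_\lambda-f=G(u_\lambda-Pf)-\Pi f$ has $H^1$-norm at most $C\lambda\|u\|$. The rescaling preserves the norms $\|\nabla\cdot\|_{L^2}$ and $\|\cdot\|_{L^4}$, so the claim follows from the Sobolev inequality.

Fix $\lambda$ so small that $\|b_s(G_\lambda-G_0)\|\le\varepsilon/2$ for $|s|\le r$. Apply Proposition 3.1 on $\Omega=\lambda B$ to the forms with coefficients $\lambda^{-1}b_s(z/\lambda)$, obtaining a family $\Phi_s$. Define $T_s$ on $L^2(B)$ by
$$(T_su)_\lambda=u_\lambda+(P_{\Phi_s}-P)Gu_\lambda .$$
If the approximation in Proposition 3.1 is accurate enough, then $\|T_s-1-b_sG_\lambda\|\le\varepsilon/2$. By Lemma 2.1, $\dim\ker T_s=p_0+1$ for some $s$.

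Finally, suppose that $T_su=0$ and $\Pi'u_\lambda=0$. Then $P_{\Phi_s}Gu_\lambda=0$, and $u$ is recovered from $PGu_\lambda=u_\lambda$. Thus $\dim\ker P_{\Phi_s}\ge p_0+1-k_0\ge N$. ∎

**Corollary 4.3.** *For the structures of Theorem 4.2, $h^{1,2}_{\partial+\bar\partial}\ge N$.*

*Proof.* A form $\gamma$ is Bott–Chern harmonic if and only if $\partial\gamma=\bar\partial\gamma=0$ and $\partial\bar\partial*\gamma=0$ [PT22]. Let $\alpha\in\mathcal H^{0,1}_{\bar\partial}$ and $\gamma=*\alpha\in A^{1,2}$. Then $\bar\partial\gamma=0$ by bidegree, $\partial\gamma=0$ because $\bar\partial^*\alpha=0$, and $\partial\bar\partial*\gamma=-\partial\bar\partial\alpha=0$. ∎

**Remark 4.4.** On a compact complex surface, $h^{1,2}_{\partial+\bar\partial}=\lceil b_1/2\rceil$ for every Hermitian metric [ST23, Section 7]. By Corollary 4.3, every $C^0$-neighbourhood of a Kähler surface contains almost Kähler structures for which this number is arbitrarily large.

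## 5. The spaces of harmonic spinors

In this section we prove Theorem B. The model is the flat cylinder $Z=T^{n-1}\times\mathbb R$. Its axial coordinate is $t=x_3$, and the other coordinates, written collectively as $x$, are angles. Spinors are antiperiodic in $x_1$ and periodic in the other angles.

Every Fourier frequency on $T^{n-1}$ has length at least $\frac12$. Hence $\|D\psi\|\ge\frac12\|\psi\|$ on $Z$. It follows that, on a complete manifold whose ends are halves of $Z$, the essential spectrum of $D$ plus a potential does not contain $0$.

Fix $N\ge2$ and consider
$$\mathcal C=\{\xi\in(\tfrac12+\mathbb Z)\times\mathbb Z:\ |\xi|=\lambda\},\qquad4\lambda^2=5^{N-1}.$$
The number $5^{N-1}$ has $4N$ representations as a sum of two squares, and in half of them the first entry is odd. So $\mathcal C$ consists of $N$ antipodal pairs $\pm\xi^1,\dots,\pm\xi^N$.

For $\xi\in\mathbb R^2\setminus\{0\}$, put
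$$X_\xi=i\,e_3(\xi_1e_1+\xi_2e_2)/|\xi|,\qquad Y=-e_1e_2,\qquad E_\xi=\{u\in Cl\otimes\mathbb C:\ X_\xi u=u\}.$$
We have $X_\xi^2=1$, $Y^2=-1$ and $X_\xi Y=-YX_\xi$. So $E_\xi$ is a graded right submodule of half dimension. For distinct $\xi,\eta\in\mathcal C$, the element $X_\xi-X_\eta$ is invertible, hence
$$E_\xi\oplus E_\eta=Cl\otimes\mathbb C.\tag{5.1}$$

**Lemma 5.1.** *There is a potential $V$, supported in $0\le t\le1$, such that the $L^2$-kernel $K$ of $D+V$ on $Z$ satisfies*
$$K\otimes\mathbb C=\bigoplus_{\xi\in\mathcal C}K_\xi,\qquad K_\xi=\{\psi_{\xi,u}:\ u\in E_\xi\}.$$
*Here $\psi_{\xi,u}=e^{i(\xi_1x_1+\xi_2x_2)+\lambda t}\,u$ for $t\le0$, and $u\mapsto\psi_{\xi,u}$ is an isomorphism of graded modules.*

*Proof.* Let $\delta=1/(2\lambda)$. Let $\vartheta_0$ be a smooth non-decreasing function, equal to $0$ for $t\le0$ and to $\pi/2$ for $t\ge\delta$. Set
$$v=\dot\vartheta_0+\lambda\sin2\vartheta_0\ge0,\qquad V=v(t)\,e_1e_2e_3 .$$
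The operator $D'=\sum_{j\ge4}e_j\partial_j$ anticommutes with $D+V-D'$. Hence elements of $K$ are annihilated by $D'$, and do not depend on $x_4,\dots,x_n$.

On the Fourier mode $\xi\in(\frac12+\mathbb Z)\times\mathbb Z$, the equation $(D+V)\psi=0$ reads
$$\dot\psi=(|\xi|X_\xi+vY)\psi .$$
The solutions decaying at $-\infty$ are $R(t)\big(\cos\vartheta(t)+\sin\vartheta(t)\,Y\big)u$ with $u\in E_\xi$, where $R>0$ and
$$\dot\vartheta=v-|\xi|\sin2\vartheta,\qquad\vartheta(0)=0 .$$
They decay at $+\infty$ exactly when $\cos\vartheta(\delta)=0$. If $|\xi|=\lambda$, then $\vartheta=\vartheta_0$, so they do.

In general, $\vartheta-\vartheta_0$ solves a scalar linear equation with source $(\lambda-|\xi|)\sin2\vartheta_0$. So $\vartheta(\delta)-\pi/2$ has the strict sign of $\lambda-|\xi|$. If $|\xi|>\lambda$, then $v\ge0$ gives $\vartheta(\delta)\in[0,\pi/2)$. If $|\xi|<\lambda$, then
$$\frac\pi2<\vartheta(\delta)\le\int v+\lambda\delta\le\frac\pi2+1<\pi .$$
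In neither case is there an $L^2$ solution. ∎

Write $K=\bigoplus_{j=1}^NK_j$, where $K_j$ is the space of real elements of $K_{\xi^j}\oplus K_{-\xi^j}$. By (5.1), evaluation at the origin $\mathrm{ev}\colon K\to Cl$ restricts to an isomorphism on each $K_j$. Put $K'=\ker\mathrm{ev}$. Then
$$\dim K=2^nN,\qquad\dim K'=2^n(N-1).$$

**Lemma 5.2.** *Every admissible form on $K'$ equals $\int_Z\langle V'\,\cdot,\cdot\rangle$ for some potential $V'$ supported in $-1<t<0$.*

*Proof.* Extend the given form to an admissible form $\tilde\sigma$ on $K$, by zero on the orthogonal complement of $K'$. Write $\tilde\sigma|_{K_j}=\sigma_j(\mathrm{ev}\,\cdot,\mathrm{ev}\,\cdot)$. Denoting by $\phi_j$ the component of $\phi$ in $K_j$, define
$$\sigma(\phi,\psi)=\tilde\sigma(\phi,\psi)-\tfrac12\sum_j\big(\sigma_j(\mathrm{ev}\,\phi_j,\mathrm{ev}\,\psi)+\sigma_j(\mathrm{ev}\,\phi,\mathrm{ev}\,\psi_j)\big).$$
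This form is admissible, agrees with $\tilde\sigma$ on $K'$, and vanishes on each $K_j\times K_j$. Extend it complex bilinearly.

Let $\{\xi,\eta\}\subset\mathcal C$ be an unordered pair with $\eta\ne\pm\xi$. By (5.1), there is an admissible form on $Cl\otimes\mathbb C$ that vanishes on $E_\xi\times E_\xi$ and on $E_\eta\times E_\eta$, and corresponds to $\sigma$ on $E_\xi\times E_\eta$. So there is $A_{\xi\eta}\in\mathcal A\otimes\mathbb C$ with
$$\langle A_{\xi\eta}u,u'\rangle=\sigma(\psi_{\xi,u},\psi_{\eta,u'}),\qquad u\in E_\xi,\ u'\in E_\eta .$$
Choose a real $\gamma\in C_c^\infty((-1,0))$ with $(2\pi)^{n-1}\int\gamma\,e^{2\lambda t}dt=1$, and set
$$V''=\gamma(t)\sum_{\{\xi,\eta\}}e^{-i(\xi+\eta)\cdot(x_1,x_2)}A_{\xi\eta}.$$

A chord of a circle that is not a diameter is determined by its midpoint. Hence the frequencies $\xi+\eta$ in this sum are distinct. They also differ from $0$ and from every $2\xi'$ with $\xi'\in\mathcal C$. Orthogonality of Fourier modes now gives $\int_Z\langle V''\cdot,\cdot\rangle=\sigma$ on $K\otimes\mathbb C$. Since $\sigma$ is real on $K$, we may take $V'=\operatorname{Re}V''$. ∎

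We now place the cylinder in $M$. The torus $T^{n-1}$ embeds in any $n$-ball as the boundary of a solid torus $T^{n-2}\times D^2$, by induction on $n$. With respect to a translation-invariant frame, the induced spin structure is a homomorphism $\mathbb Z^{n-1}\to\mathbb Z_2$. It is non-zero on the meridian $\partial D^2$. In a suitable basis of $\mathbb Z^{n-1}$ it is therefore the spin structure chosen for $Z$.

Fix such a torus in the given open set. Modify the given metric inside that set so that a collar of the torus is isometric to $T^{n-1}\times[-1,1]\subset Z$. Cut $M$ along the torus and insert $T^{n-1}\times[-L,L]$. The result $M_L$ is the spin manifold $M$ with a new metric.

Let $M_\infty$ be obtained by attaching two half-cylinders to the cut manifold instead. Let $k_0$ be the dimension of the $L^2$-kernel of its Dirac operator. The number $k_0$ is finite and **does not depend on $N$**.

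Let $T=D+V$ on $M_L$. Choose functions with $\chi_1^2+\chi_2^2=1$ and $|d\chi_i|\le C/L$, such that $\chi_1=1$ on $|t|\le L/3$ and $\chi_1$ is supported in $|t|\le2L/3$.

**Lemma 5.3.** *There is $c>0$ such that, for all large $L$, the operator $T$ has at most $2^nN+k_0$ eigenvalues in $(-c,c)$, counted with multiplicity.*

*Proof.* Choose $c$ so that $D+V$ on $Z$ and $D$ on $M_\infty$ have no non-zero spectrum in $(-2c,2c)$. Regard $\chi_1\psi$ as a spinor on $Z$ and $\chi_2\psi$ as a spinor on $M_\infty$. Requiring each to be orthogonal to the corresponding kernel imposes at most $2^nN+k_0$ linear conditions on $\psi$. Under these conditions,
$$\|T\psi\|^2=\sum_i\|T(\chi_i\psi)\|^2-\sum_i\|d\chi_i\cdot\psi\|^2\ge(4c^2-CL^{-2})\|\psi\|^2\ge c^2\|\psi\|^2 .$$
The min–max principle gives the claim. ∎

**Theorem 5.4.** *For every $N\ge2$ there is a metric on $M$, equal to the given one outside the given open set, whose $Cl$-linear Dirac operator satisfies*
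$$\dim_{\mathbb R}\ker D\ge2^n(N-2)-k_0 .$$

*Proof.* Constants below may depend on $N$, but not on $L$ or on the parameters $s$, $r$, $\varepsilon$.

Let $W$ be the sum of the eigenspaces of $T$ with eigenvalue in $(-c,c)$. It is a graded submodule. Let $\pi$ be the orthogonal projection onto $W$. The metrics of $M_L$ have uniformly bounded scalar curvature, so the Lichnerowicz formula gives
$$\|\psi\|_{H^1}\le C(\|T\psi\|+\|\psi\|).$$
In particular, the inverse of $T$ on $W^\perp$ is uniformly bounded from $L^2$ to $H^1$, and $\|\psi\|_{H^1}\le C\|\psi\|$ on $W$.

Define a map of graded modules
$$\iota\colon K'\to W,\qquad\iota\phi=\pi(\chi_1\phi).$$
Since $\|T(\chi_1\phi)\|\le C\|\phi\|/L$, we have
$$\|\iota\phi-\chi_1\phi\|+\|T\iota\phi\|\le C\|\phi\|/L.\tag{5.2}$$
In particular, $\iota$ is injective for large $L$.

Let $s$ range over the finite-dimensional space of admissible forms on $K'$. By Lemma 5.2, we can choose potentials $V'_s$, linear in $s$, that induce $s$. Apply Proposition 3.2 on $T^{n-1}\times(-2,2)\subset M_L$ to the family $V+V'_s$ with $|s|\le r$. We obtain a family of admissible operators
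$$T_s=U_s^TD_{\theta_s}U_s\approx_\varepsilon T+V'_s .$$

For small $r$ and $\varepsilon$, the compression of $T_s$ to $W^\perp$ is invertible, with uniformly bounded inverse. So the Schur complement $S(T_s)\colon W\to W$ of (2.2) is defined, and it is admissible. The off-diagonal blocks of $T$ vanish, so those of $T_s$ are $O(|s|+\varepsilon)$. Consequently
$$F(s):=\langle S(T_s)\,\iota\,\cdot,\iota\,\cdot\rangle$$
is an admissible form on $K'$, depends continuously on $s$, and by (5.2) satisfies
$$|F(s)-s|\le C\big(|s|^2+\varepsilon+L^{-1}\big).$$
Choose $r$ small, then $L$ large, and then $\varepsilon$ small, so that the right-hand side is at most $r$. By Brouwer's theorem, $F(s)=0$ for some $s$.

For this $s$, the operator $S(T_s)$ maps $\iota K'$ into the orthogonal complement of $\iota K'$ in $W$. By (2.2) and Lemma 5.3,
$$\dim\ker D_{\theta_s}=\dim\ker S(T_s)\ge2\dim K'-\dim W\ge2^n(N-2)-k_0 .$$
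The metric defined by $\theta_s$ is the required one. ∎

Since $N$ is arbitrary and $k_0$ is fixed, Theorem B follows.
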